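\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\Delta}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Relaxation of a BCS condensate and the roots of its Weyl matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the mean field BCS equations with an arbitrary finite density of states and arbitrary initial data. The determinant of the associated Weyl matrix is conserved. We show that in every long time limit its outer factor splits off as a scalar, so that the remaining motion is governed by the inner factor alone. If the inner factor consists of $m$ roots, the order parameter approaches the solutions of a system of $m$ spins. If the band is bounded and the roots are simple, it approaches one such solution. This proves the root rule of Yuzbashyan, Tsyplyatyev and Altshuler for the dynamical phases of a quenched superconductor. No smallness is assumed.
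\end{abstract}
\maketitle

\section{Introduction.}

\subsection{\bf The quench problem.}
An integrable system with finitely many degrees of freedom typically winds around a torus for ever. When the degrees of freedom fill a continuum, most of them may fall out of step, and a collective variable may end up governed by the few that remain. A well known instance is the order parameter $\D(t)$ of a superconductor after a sudden change of the interaction. Three regimes were predicted, and they have been observed in a cavity experiment, \cite{Y}.
\begin{itemize}
\item Phase I. The order parameter decays to zero, \cite{BL,YD}.
\item Phase II. Its modulus tends to a positive constant, \cite{VK,YTA}.
\item Phase III. Its modulus keeps oscillating periodically, \cite{BLS,BL}.
\end{itemize}
Yuzbashyan, Tsyplyatyev and Altshuler, \cite{YTA}, proposed a rule which reads the regime off a conserved analytic function $Q$. It is the basis of the quench phase diagrams in \cite{YDGF}. We phrase it as follows.

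\medskip\noindent
{\bf Problem.} {\it Suppose $Q$ has $m$ pairs of non-real roots. Show that for large times $\D(t)$ behaves as the order parameter of a system of $m$ spins with the same roots.}

\medskip\noindent
The cases $m=0,1,2$ are the three phases. In this paper we prove the rule. We also find the form which it takes for completely general data.

\subsection{\bf The BCS equations.}
Fix a real coupling constant $g\ne0$ and a finite positive measure $\nu$ on $\R$, the density of states. A {\it state} is a measurable field of Anderson spins $s:\R\to\R^3$ with $|s|\le1$. We identify it with the traceless Hermitian matrix $S=s\cdot\sigma$, where $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices. The equations of motion are
\begin{equation}\label{bcs}
i\dot S(\e,t)=[H(\e,t),S(\e,t)],\qquad
H(z,t)=\begin{pmatrix}z&-\D(t)\\-\overline{\D(t)}&-z\end{pmatrix},
\end{equation}
with the self-consistency condition
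$$
\D(t)=g\int S_{12}(\e,t)\,d\nu(\e).
$$
Each spin keeps its length, so relaxation is to be understood in a weak sense. We give the states the weak$^*$ topology of $L^\infty(\nu)$. It is compact and metrizable, and $\D$ is a continuous function of the state. A {\it limit state} of a solution is the limit of a sequence $s(t_n)$ with $t_n\to+\infty$.

\subsection{\bf The Weyl matrix.}
Our setting resembles that of Vaninsky's treatment of the Camassa--Holm equation, \cite{V}. There a point of the phase space is traded for a Cauchy sum, the Weyl function, and the dynamics becomes a statement about analytic functions. Roots serve as infinite--dimensional Jacobi ellipsoidal coordinates. They are compared with the function itself through its multiplicative representation, in a theorem of Nazarov and Yuditskii.

For \eqref{bcs} the corresponding object is
\begin{equation}\label{weyl}
L(z)=\sigma_3+g\int\frac{S(\e)}{\e-z}\,d\nu(\e),\qquad z=x+iy\in\C_+ .
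\end{equation}
Up to a constant factor this is the Lax vector of \cite{YAKE,YTA}. The zeros of $L_{12}$ are the ellipsoidal coordinates of the problem, \cite{Sk}. We call $L$ the Weyl matrix, because for large $y$ its eigenvectors are the Weyl solutions of the Dirac system $i\dot\psi=H\psi$. It determines the state, and
\begin{equation}\label{rec}
\D=-\lim_{y\to\infty}iy\,L_{12}(iy).
\end{equation}

The function $Q=-\det L$ is conserved, and $L^2=QI$. Its multiplicative representation is
$$
Q=\Theta\,\phi^2,\qquad \Theta\ \text{inner},\qquad \phi\ \text{outer}.
$$
The two factors play different roles for large times.

\begin{thm}\label{one}
For any $\nu$, $g$ and any initial state, the Weyl matrix of every limit state has the form
$$
L_\infty=\phi\,N,
$$
where $N$ is bounded and holomorphic in $\C_+$, $N^2=\Theta I$, and $N=\Theta N^*$ almost everywhere on $\R$.
\end{thm}

Here and below $^*$ is the adjoint matrix, and ``almost everywhere'' refers to Lebesgue measure. The conditions on $N$ involve only $\Theta$.

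\subsection{\bf Finitely many roots. The spectral class.}
To say that $Q$ has just $m$ roots $z_1,\dots,z_m\in\C_+$, counted with multiplicity, means for us that
\begin{equation}\label{fin}
\Theta=\frac{p}{\bar p},\qquad p(z)=\prod_{j=1}^m(z-z_j),\qquad \bar p(z)=\prod_{j=1}^m(z-\bar z_j).
\end{equation}
This holds, for some $m$, whenever $s\,d\nu$ has a compactly supported piecewise analytic density. It also holds for a compactly supported H\"older density if $Q$ has no real zeros; see Lemma \ref{crit}. We put $f=\phi/\bar p$ and choose the sign of $\phi$ so that $z^mf(z)\to1$ as $z\to i\infty$.

Let $\TT$ be the compact set of polynomials $P(z)=\sigma_3z^m+\dots$ with traceless Hermitian coefficients such that $P^2=p\bar p\,I$. Write $P_{12}=-\D_Pz^{m-1}+\dots$, with $\D_P=0$ for $m=0$. The equation
\begin{equation}\label{red}
i\dot P=[H,P],\qquad \D=\D_P,
\end{equation}
defines a flow on $\TT$. This is the system of $m$ spins. Indeed, for distinct real $\e_1,\dots,\e_m$ the matrix $P/\prod(z-\e_j)$ has the form \eqref{weyl} with $\nu$ carried by these points. We write $\D_P(t)$ for the order parameter of the solution which starts at $P$.

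\begin{thm}\label{two}
Assume \eqref{fin}. Then every limit state has $L_\infty=fP$ with $P\in\TT$, and for every $T>0$
$$
\lim_{t\to+\infty}\ \min_{P\in\TT}\ \max_{|\tau|\le T}|\D(t+\tau)-\D_P(\tau)|=0 .
$$
In particular, $\D(t)\to0$ if $m=0$, and $|\D(t)|\to\im z_1$ if $m=1$.
\end{thm}

This leaves room for a slow drift along $\TT$. The next theorem excludes it.

\begin{thm}\label{three}
Assume \eqref{fin}. Suppose that $\nu$ has compact support and that the roots are simple. Then there is a solution $P(z,t)$ of \eqref{red} such that, as $t\to+\infty$,
$$
\D(t)-\D_P(t)\to0,\qquad L(z,t)-f(z)P(z,t)\to0\quad(z\in\C_+).
$$
It is quasi-periodic, with frequencies $\omega_1,\dots,\omega_m$ which depend only on the roots.
\end{thm}

We do not obtain rates of convergence. We also do not decide whether there is a drift when the roots are multiple or $\Theta$ is not rational.

\subsection{\bf Earlier work.}
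Volkov and Kogan, \cite{VK}, treated the linearized equations. Finite spin systems were integrated in \cite{YAKE}, and solutions which reduce to a few spins were studied in \cite{BLS,YKA}. The rule and the resulting formulas for the final state are due to \cite{YTA,BL,YD,YDGF}. These derivations rest on a dephasing hypothesis for the continuum, supported by linearization and by numerics. We know of no proof of that hypothesis. The rigorous result of Frank, Hainzl, Schlein and Seiringer, \cite{FHSS}, concerns small order parameters near the critical temperature.

In spectral terms Theorem \ref{one} says that the limit points of the potential $\D$ are reflectionless. For self-adjoint operators such statements go back to Breimesser and Pearson, \cite{BP}, and Remling, \cite{R}. Their proofs use the Herglotz property of the Weyl functions. Our Dirac system is of focusing type and lacks this property. We use instead the conservation of $\|L\|$ on the real axis, together with two classical tools, Privalov's sawtooth domains and the Marcinkiewicz integral, \cite{St}. In Theorem \ref{three} we borrow from Widom, \cite{W}, and Peherstorfer and Yuditskii, \cite{PY}, the idea of following the monodromy of a multivalued bounded function.

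\subsection{\bf Organization of the paper.}
Section 2 lists the function theory we need. Section 3 constructs the flow and bounds the Weyl matrix. The growth of the Weyl solutions is studied in Section 4. In Section 5 we carry this information to the real axis and prove Theorem \ref{one}. Section 6 contains the reduction to finitely many spins. In Section 7 we introduce the spectral curve and prove Theorem \ref{three}. Section 8 works out the three phases.

\section{Facts from function theory}

The following statements are classical; see \cite{D}, Chapters 2, 3, 10 and 11.

\smallskip
{\bf A.} The Smirnov class $N^+$ of $\C_+$ consists of the quotients of a bounded holomorphic function by a bounded outer one. It is an algebra, and it contains the Cauchy integrals of finite measures. A nonzero $u\in N^+$ has finite nonzero nontangential limits a.e., the function $\log|u(\e)|/(1+\e^2)$ is integrable, and $u$ is the product of an inner and an outer function.

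\smallskip
{\bf B.} If $u\in N^+$, $F$ is outer and $|u|\le|F|$ a.e. on $\R$, then $|u|\le|F|$ in $\C_+$. The same holds for the operator norm of a matrix with entries in $N^+$.

\smallskip
{\bf C.} Let $U$ be $\C_+$ or a Jordan domain with rectifiable boundary. A bounded holomorphic function in $U$ has nontangential limits a.e. with respect to arc length. They are nonzero a.e. unless the function vanishes identically. If a uniformly bounded sequence of such functions converges pointwise in $U$, then the boundary values converge weak$^*$ to those of the limit.

\section{The spectral problem}

Given a continuous function $\D(t)$, let $\Psi(z,t)$ solve
$$
i\dot\Psi=H(z,t)\Psi,\qquad \Psi(z,0)=I .
$$
It is entire in $z$ and $\det\Psi=1$. For any vector solution,
$$
\frac d{dt}|\psi|^2=2y\,(|\psi_1|^2-|\psi_2|^2).
$$
Hence $\Psi\in SU(2)$ for real $z$, and
\begin{equation}\label{type}
\|\Psi(z,t)^{\pm1}\|\le e^{y|t|},\qquad y\ge0 .
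\end{equation}
Equation \eqref{bcs} means that $S(\e,t)=\Psi(\e,t)S(\e,0)\Psi(\e,t)^{-1}$. Put $\D_*=|g|\,\nu(\R)$.

\begin{lem}\label{flow}
Every state generates a unique global solution, and $|\D|\le\D_*$. If the initial states converge, then so do the states at any time, and the order parameters converge locally uniformly in $t$.
\end{lem}

{\it Proof.} It is enough to take $t\ge0$. For real $z$ the matrices built from two potentials satisfy $\|\Psi-\tilde\Psi\|\le\int_0^t|\D-\tilde\D|$. So the self-consistency condition is a globally Lipschitz Volterra equation for $\D$, and it has a unique solution. If $S^n\to S$ at $t=0$, then
$$
|\D^n(t)-\D(t)|\le2\D_*\int_0^t|\D^n-\D|
+\Big|g\int\big(\Psi(S^n-S)|_{t=0}\Psi^{-1}\big)_{12}\,d\nu\Big| .
$$
The last term tends to zero for each $t$ and is equicontinuous in $t$. Gronwall's inequality gives $\D^n\to\D$ locally uniformly. Then $\Psi^n\to\Psi$ uniformly in $\e$, and the states converge. $\blacksquare$

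\medskip
The entries of $L$ belong to $N^+$, and $Q(iy)\to1$ as $y\to\infty$. Since $|Q|\le\|L\|^2$, fact A shows that there is an outer function $F$ with
$$
|F(\e)|=\|L(\e+i0,0)\|\quad\text{a.e.}
$$

\begin{lem}\label{lax}
For all $t$ and all $z\in\C_+$,
$$
L(z,t)=\Psi(z,t)L(z,0)\Psi(z,t)^{-1},\qquad \|L(z,t)\|\le|F(z)| .
$$
Thus $Q$ is conserved, and every limit state has the same $Q$.
\end{lem}

{\it Proof.} We have $H(\e)=H(z)+(\e-z)\sigma_3$. Therefore
$$
i\dot L=[H(z),L-\sigma_3]+g\Big[\sigma_3,\int S\,d\nu\Big]=[H(z),L],
$$
because by self-consistency the second commutator equals $[H(z),\sigma_3]$. This proves the first formula. For real $z$ the conjugation is unitary, so $\|L(\e+i0,t)\|=|F(\e)|$ a.e. Fact B gives the bound. Finally, convergence of states implies pointwise convergence of $L$. $\blacksquare$

\section{Growth of the Weyl solutions}

Let $\Omega=\{z\in\C_+:Q(z)\ne0\}$. This set is connected. For a local branch $q=\sqrt Q$ in $\Omega$ we introduce
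$$
\Pi_\pm(z)=\frac12\Big(I\pm\frac{L(z,0)}{q}\Big),\qquad
\kappa(z)=\frac{|F(z)|}{|Q(z)|^{1/2}}\ge1 .
$$
The matrices $\Pi_\pm$ are complementary projections of rank one. By Lemma \ref{lax},
\begin{equation}\label{proj}
1\le\|\Psi(z,t)\Pi_\pm(z)\Psi(z,t)^{-1}\|\le\kappa(z)\qquad\text{for all }t .
\end{equation}
The functions
$$
u_t^\pm(z)=\log\|\Psi(z,t)\Pi_\pm(z)\|
$$
are continuous and subharmonic. They are interchanged when $q$ changes sign. The next lemma shows that they are harmonic up to an error which does not grow with time.

\begin{lem}\label{sum}
For $t\ge0$ we have $|u_t^\pm|\le ty+\log\kappa$ and $0\le u_t^++u_t^-\le2\log\kappa$.
\end{lem}

{\it Proof.} The first bound follows from \eqref{type} and \eqref{proj}. Let $v_\pm$ be unit vectors in the ranges of $\Pi_\pm$. Then
$$
\|\Pi_\pm\|=\frac1{|\det(v_+,v_-)|},\qquad
\|\Psi\Pi_\pm\Psi^{-1}\|=\frac{|\Psi v_+|\,|\Psi v_-|}{|\det(v_+,v_-)|},
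$$
and $\|\Psi\Pi_\pm\|=|\Psi v_\pm|\,\|\Pi_\pm\|$. Hence
$$
\|\Psi\Pi_+\|\,\|\Psi\Pi_-\|=\|\Pi_+\|\,\|\Psi\Pi_+\Psi^{-1}\|,
$$
and \eqref{proj} applies. $\blacksquare$

\begin{lem}\label{lyap}
Every sequence $t_n\to+\infty$ has a subsequence along which $u^\pm_{t_n}/t_n\to\pm h$, locally uniformly in $\Omega$ for each branch of $q$. The function $h$ is harmonic, and it does not vanish identically on any open set.
\end{lem}

{\it Proof.} Take a closed disc in $\Omega$. Let $v_n$ be the harmonic function which agrees with $u^+_{t_n}$ on its boundary. By subharmonicity and Lemma \ref{sum}, in the disc
$$
u^+_{t_n}\le v_n,\qquad u^-_{t_n}\le-v_n+C,\qquad u^+_{t_n}\ge-u^-_{t_n}\ge v_n-C .
$$
The functions $v_n/t_n$ are uniformly bounded. Normal families and a diagonal choice give the convergence.

Now let $y>\D_*$ and let $\psi$ be the first column of $\Psi$. Then
$$
\frac d{dt}\big(|\psi_1|^2-|\psi_2|^2\big)\ge2(y-\D_*)|\psi|^2
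\ge2(y-\D_*)\big(|\psi_1|^2-|\psi_2|^2\big),
$$
so that $\|\Psi\|\ge e^{(y-\D_*)t}$. Since $\Psi=\Psi\Pi_++\Psi\Pi_-$, we get $|h|\ge y-\D_*$. If $h$ vanished on an open set, continuation along paths would make it vanish throughout $\Omega$. $\blacksquare$

\section{Dephasing on the real axis}

In this section we prove Theorem \ref{one}. For a compact set $E\subset\R$ of diameter less than $r/8$, the {\it sawtooth domain} over $E$ is
$$
U(E,r)=\{x+iy:\ \dist(x,E)<y<r\}.
$$
It is the union of the cones $\{|x-\e|<y<r\}$ with $\e\in E$. It is a Jordan domain with rectifiable boundary.

The zeros of $Q$ may accumulate anywhere on $\R$, and $h$ may change sign arbitrarily close to $\R$. Nevertheless, one of the two Weyl solutions decays above almost every real point.

\begin{lem}\label{saw}
Let $t_n$ be a subsequence from Lemma \ref{lyap}. Up to a null set, $\R$ is a countable union of compact sets $E'$ with the following property. There are a domain $U(E',r')\subset\Omega$, a choice $\Pi$ of one of the projections $\Pi_\pm$ in it, and constants $c,C>0$, such that for all large $n$
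$$
\|\Psi(z,t_n)\Pi(z)\|\le Ce^{-ct_ny},\qquad z\in U(E',r').
$$
\end{lem}

{\it Proof. Step 1.} By fact A, $\kappa$ has a finite nontangential limit a.e. So, up to a null set, $\R$ is covered by countably many compact sets $E$ such that $\kappa$ is bounded on $\overline U\cap\C_+$, where $U=U(E,r)$ for some $r$. Fix one such $E$ and a branch of $q$ on $\overline U\cap\C_+$. Put $d(x)=\dist(x,E)$.

Let $h_n$ be the harmonic function in $U$ with the continuous boundary values
$$
\max\big(-y,\ \min(y,\ u^+_{t_n}/t_n)\big)\quad\text{on }\partial U\cap\C_+,\qquad 0\quad\text{on }E .
$$
Then $|h_n|\le y$ in $U$. Lemma \ref{sum} gives $|h|\le y$. It also bounds the subharmonic functions $u^\pm_{t_n}\mp t_nh_n$ from above near $\partial U$, uniformly in $n$. Hence
\begin{equation}\label{maj}
u^\pm_{t_n}\le\pm t_nh_n+C\qquad\text{in }U .
\end{equation}

{\it Step 2. We compare $h_n$ with $h$.} Fix $0<\delta<r$. On $\partial U\cap\{y\ge\delta\}$ we have $|h_n-h|\le\alpha_ny$, where $\alpha_n=\alpha_n(\delta)\to0$. On the rest of $\partial U$ we have $y=d(x)$ and $|h_n-h|\le2y$.

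Let $\rho_\delta$ be the Poisson integral in $\C_+$ of the function $d\cdot1_{\{d\le2\delta\}}$. If $0<d(x)<\delta$, this function is at least $d(x)/2$ on the interval of radius $d(x)/2$ about $x$. So $\rho_\delta(x+id(x))\ge c_0\,d(x)$ with an absolute constant $c_0>0$. By the maximum principle,
$$
|h_n-h|\le\alpha_ny+2c_0^{-1}\rho_\delta\qquad\text{in }U .
$$
If $z$ lies in the cone with vertex $\e\in E$, then $|x'-\e|\le3|x'-z|$ for all real $x'$. Therefore, in this cone,
\begin{equation}\label{marc}
|h_n-h|\le\big(\alpha_n+C_0J_\delta(\e)\big)\,y,\qquad
J_\delta(\e)=\int_{\{d\le2\delta\}}\frac{d(x')}{(x'-\e)^2}\,dx',
\end{equation}
where $C_0$ is absolute. By Fubini's theorem, $\int_EJ_\delta\le2\,|\{0<d\le2\delta\}|$. Thus $J_\delta$ decreases to zero a.e. on $E$ as $\delta\to0$.

{\it Step 3. We show that $h/y$ has a nonzero nontangential limit a.e. on $E$.} Since $|h|\le y$ in $U$, the holomorphic function $h_x-ih_y$ is bounded in the smaller Jordan domain $\{2d(x)<y<r/2\}$. It is not identically zero, by Lemma \ref{lyap} and the bound $|h|\le y$. At a point of density $\e$ of $E$ the smaller domain contains truncated cones of every aperture. By fact C, at almost every such point $\nabla h$ has a nontangential limit $(a,b)\ne(0,0)$. Then
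$$
h(z)=a(x-\e)+by+o(y)
$$
in every cone. The bound $|h|\le y$ forces $a=0$, and so $b\ne0$.

{\it Step 4.} By Steps 2 and 3, up to a null set $E$ is a countable union of compact sets $E'$ with the following properties. For some $c,r',\delta>0$ and a fixed sign,
$$
\pm h\ge2cy\quad\text{in }U(E',r')\subset U,\qquad\qquad C_0J_\delta\le c/2\quad\text{on }E' .
$$
By \eqref{marc}, $\pm h_n\ge cy$ in $U(E',r')$ for large $n$. Now \eqref{maj} gives the assertion with $\Pi=\Pi_\mp$. $\blacksquare$

\medskip
{\it Proof of Theorem \ref{one}.} Let $s(t_n)\to s_\infty$. For real $\e$ consider the linear maps
$$
V_n(\e):X\mapsto\Psi(\e,t_n)X\Psi(\e,t_n)^{-1}
$$
of the three--dimensional space of traceless complex matrices. They are uniformly bounded and commute with $X\mapsto X^*$. We pass to a subsequence for which Lemma \ref{lyap} holds and $V_n\to V$ weak$^*$ in $L^\infty(\R)$.

The functions $L(\cdot,t_n)/F$ are bounded by one and converge pointwise to $L_\infty/F$. By fact C,
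\begin{equation}\label{bv}
L_\infty(\e+i0)=V(\e)\,L(\e+i0,0)\quad\text{a.e.}
\end{equation}

Take $E'$ and $\Pi$ from Lemma \ref{saw}. The adjugate of the matrix $\Psi\Pi$ is $(I-\Pi)\Psi^{-1}$, and it has the same norm. So for any constant matrix $X$ the holomorphic functions
$$
\Psi(z,t_n)\,\Pi(z)X(I-\Pi(z))\,\Psi(z,t_n)^{-1}
$$
are uniformly bounded in $U(E',r')$ and tend to zero there. By fact C, $V(\e)$ annihilates $\Pi X(I-\Pi)$ a.e. on $E'$. Letting $X$ run through a basis, we see that $V(\e)$ annihilates a nonzero nilpotent matrix $Y$. Then it annihilates $Y^*$ as well, and $Y,Y^*$ are linearly independent. Hence $V(\e)$ has rank at most one for almost every $\e\in\R$. Its range is invariant under $^*$, so it is spanned by a Hermitian matrix.

By \eqref{bv}, $L_\infty(\e+i0)$ is a complex multiple of a traceless Hermitian matrix. Since $L_\infty^2=QI$, it follows that
$$
\|L_\infty\|^2=|Q|=|\phi|^2,\qquad L_\infty=\frac Q{|Q|}\,L_\infty^*\qquad\text{a.e. on }\R .
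$$
Put $N=L_\infty/\phi$. By fact B, $\|N\|\le1$ in $\C_+$. Clearly $N^2=\Theta I$. As $Q/|Q|=\Theta\,\phi/\overline\phi$ on $\R$, the second identity becomes $N=\Theta N^*$. $\blacksquare$

\section{Reduction to finitely many spins}

{\it Proof of Theorem \ref{two}.} Take $N$ from Theorem \ref{one} and put $P=\bar pN$. Then $L_\infty=fP$ and $P^2=p\bar p\,I$. On the real axis
$$
P=\bar p\,\Theta N^*=pN^*=P^* .
$$
Since $P$ is bounded by $C(1+|z|)^m$ in $\C_+$, it extends by reflection to a polynomial of degree at most $m$ with Hermitian coefficients. We have $L_\infty\to\sigma_3$ and $z^mf\to1$ as $z\to i\infty$. So $P\in\TT$, and by \eqref{rec} the order parameter of the limit state is $\D_P$.

By Lemma \ref{flow}, the solution which starts from a limit state consists of limit states. Its Weyl matrix is therefore $fP(z,\tau)$, and by Lemma \ref{lax} the polynomial $P(z,\tau)$ solves \eqref{red}. Any sequence $t_n\to+\infty$ has a subsequence along which $s(t_n)$ converges. Along it $\D(t_n+\tau)\to\D_P(\tau)$ uniformly for $|\tau|\le T$. This proves the limit relation.

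For $m=0$ the set $\TT$ is the single point $\sigma_3$. For $m=1$ we have $P_{11}=z-\mu$ with real $\mu$, and $(z-\mu)^2+|\D_P|^2=p\bar p$. This says that $z_1=\mu+i|\D_P|$. $\blacksquare$

\medskip
We now verify hypothesis \eqref{fin} for the data mentioned in the introduction.

\begin{lem}\label{crit}
Let $\nu$ have compact support. Suppose that for each real $a$ there are $c>0$ and an integer $j\ge0$ such that $|Q(z)|\ge c|z-a|^j$ for $z\in\C_+$ near $a$. Then \eqref{fin} holds. This is the case if $s\,d\nu$ has a density of either of two kinds:

{\rm(i)} it is real analytic on each of finitely many closed intervals and vanishes elsewhere;

{\rm(ii)} it is H\"older continuous on $\R$, and $Q(\e+i0)$ never vanishes.
\end{lem}

{\it Proof.} The zeros of $Q$ accumulate neither on $\R$ nor at infinity, where $Q\to1$. Let $B$ be the finite Blaschke product with these zeros. By compactness there are finitely many real points $a_l$, possibly repeated, such that
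$$
|Q(z)|\ge c\,|B(z)|\prod_l\Big|\frac{z-a_l}{z+i}\Big|\qquad\text{in }\C_+ .
$$
The last product is the modulus of an outer function. So $B/Q$ and $Q/B$ both belong to $N^+$, and $Q/B$ is outer.

In case (ii), $Q$ is continuous up to $\R$ and we take $j=0$. In case (i), near $a$ we have $L=A_0(z)+A_1(z)\log(z-a)$ with $A_0,A_1$ holomorphic at $a$. Hence
$$
Q=(z-a)^j\big(\pi_a(\log(z-a))+o(1)\big),
$$
where $\pi_a$ is a nonzero polynomial of degree at most two. Since $|\log(z-a)|\to\infty$, the lower bound follows. $\blacksquare$

\section{The spectral curve. Asymptotic phase}

Here we prove Theorem \ref{three}. For $m=0$ it is contained in Theorem \ref{two}, so let $m\ge1$.

The curve $w^2=p(z)\bar p(z)$ is a compact Riemann surface with two infinities $\infty_\pm$, at which $w\sim\pm z^m$. There is a harmonic function $\eta$ on its finite part such that $\eta\mp\im z$ is bounded at $\infty_\pm$. It is unique up to a constant, which we fix by making $\eta$ odd under $w\to-w$. By uniqueness $\eta$ is also odd under $(z,w)\to(\bar z,\bar w)$. Hence it vanishes over the real axis.

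Let $k$ be the Abelian integral with $\im k=\eta$ and $k=z+O(1/z)$ at $\infty_+$. Put $q=fw$, so that $q^2=Q$. We continue the pair $(q,k)$ from $\infty_+$ along paths in $\Omega=\C_+\setminus\{z_1,\dots,z_m\}$. Fix generating loops, the $j$-th of which encircles $z_j$. Along it
$$
(q,k)\longrightarrow(-q,\ \omega_j-k),
$$
and $\omega_j$ is real because $\eta$ is odd. These are the frequencies of the theorem; we write $\omega=(\omega_1,\dots,\omega_m)$. Along an arbitrary loop $(q,k)$ goes to $\pm(q,k+c)$, where $c$ is an integer combination of the $\omega_j$.

We remove the growth of $\Psi$ by introducing the multivalued matrices
$$
\Phi(z,t)=\Psi(z,t)\big(e^{itk}\Pi_++e^{-itk}\Pi_-\big),\qquad
G_{t',t}(z)=\Phi(z,t')\Phi(z,t)^{-1}.
$$
They do not change under $(q,k)\to(-q,-k)$. They have determinant one, and
\begin{equation}\label{inter}
G_{t',t}(z)L(z,t)=L(z,t')G_{t',t}(z).
\end{equation}
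The proof of the theorem rests on two lemmas.

\begin{lem}\label{bound}
For all $t,t'$ and every branch,
\begin{equation}\label{est}
\big\|e^{\pm i(t'-t)k}\,\Psi(z,t')\Pi_\pm(z)\Psi(z,t)^{-1}\big\|\le\kappa(z).
\end{equation}
In particular, $\|G_{t',t}\|\le2\kappa$. The initial branch of $G_{t',t}$ extends holomorphically to a fixed neighborhood of $z=\infty$. There it is bounded uniformly in $t,t'$, and $G_{t',t}(\infty)=I$.
\end{lem}

{\it Proof.} Since $\nu$ has compact support, $L=\sigma_3+O(1/z)$ is holomorphic in a neighborhood of infinity which does not depend on time. There the eigenvector with eigenvalue $q$ is $(1,\chi)$, where $\chi=L_{21}/(L_{11}+q)=O(1/z)$. A solution which starts in this direction remains an eigenvector, and its first component satisfies $i\dot\psi_1=(z-\D\chi)\psi_1$. So for fixed $t,t'$
$$
\psi_1(t')=e^{-i(t'-t)z}\big(1+O(1/z)\big)\psi_1(t).
$$
The other eigenvector is treated in the same way. Thus both matrices in \eqref{est} are holomorphic at infinity, and their sum $G_{t',t}$ equals $I$ there.

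Next consider the single-valued function
$$
v(z)=\log\max_\pm\Big(e^{\mp(t'-t)\eta}\,
\big\|\Psi(z,t')\Psi(z,t)^{-1}(L(z,t)\pm q)\big\|\Big)-\log2|F(z)| .
$$
It is subharmonic in $\Omega$ and bounded above near the points $z_j$, so it is subharmonic in $\C_+$. We have $\|L\pm q\|\le2|F|$, and on the real axis $\Psi$ is unitary and $\eta=0$. Hence $\limsup v\le0$ at every real point. Near infinity $v$ is bounded above, by the first paragraph and because $|F|\ge|q|$. The Phragm\'en--Lindel\"of principle gives $v\le0$, which is \eqref{est}.

The boundary values of $F$ are bounded outside a compact interval, so $\kappa$ is bounded near infinity in $\C_+$. For large real $z$ the projections $\Pi_\pm$ are orthogonal and $k$ is real, so $G_{t',t}$ is unitary. By reflection, the bound $\|G_{t',t}\|\le2\kappa$ passes to the lower half of the neighborhood. $\blacksquare$

\begin{lem}\label{rigid}
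Let $t_n,t_n'\to+\infty$, and let $(t_n'-t_n)\,\omega\to0$ in $(\R/2\pi\mathbb Z)^m$. If $s(t_n)$ and $s(t_n')$ converge, then their limits coincide.
\end{lem}

{\it Proof.} Let $L_1,L_2$ be the Weyl matrices of the two limits. Since $\Phi(\cdot,t)=G_{t,0}$, we may assume that $\Phi(\cdot,t_n)\to\Phi_1$ and $\Phi(\cdot,t_n')\to\Phi_2$ locally uniformly on the universal cover of $\Omega$. Put
$$
G=\Phi_2\Phi_1^{-1}=\lim G_{t_n',t_n}.
$$
By \eqref{inter} and Lemma \ref{bound},
$$
GL_1=L_2G,\qquad \det G=1,\qquad \|G\|\le2\kappa,\qquad G(\infty)=I .
$$
We shall show that $G=I$.

By \eqref{est}, continuation along a loop changes $G_{t_n',t_n}$ by at most $2\kappa\,|e^{i(t_n'-t_n)c}-1|$. This tends to zero, so $G$ is single-valued. The roots are simple, so $\kappa=O(|z-z_j|^{-1/2})$ and the singularities of $G$ at the $z_j$ are removable. Since $\kappa\,|\phi/F|=|\Theta|^{-1/2}$, the function $G\phi/F$ is bounded in $\C_+$. Thus the entries of $G$ belong to $N^+$.

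Now we compute the boundary values. With finitely many exceptions, $dk/dz\ne0$ at a real point. Take a small half-disc in $\C_+$ centered at such a point and fix a branch in it. After replacing $(q,k)$ by $(-q,-k)$ if necessary, we have $\eta>0$ in the half-disc. By \eqref{est},
$$
\|e^{itk}\Psi\Pi_-\|\le\kappa\,e^{-2t\eta}.
$$
We multiply by $\phi/F$ and apply fact C. On any part of the diameter where $\kappa$ is bounded we obtain, in the weak$^*$ sense,
\begin{equation}\label{weak}
\Phi(t_n)\to\Phi_1,\qquad \Phi(t_n')\to\Phi_2,\qquad e^{itk}\Psi\Pi_-\to0\quad(t\to+\infty).
\end{equation}

On the diameter let $\widehat\Pi$ be the orthogonal projection onto the range of $\Pi_-$, and put $R=\Pi_--\widehat\Pi$. Then $R=\widehat\Pi R=\Pi_-R$ and $R^2=0$. The definition of $\Phi$ becomes
$$
\Phi(t)=W_t\,(I+R)-\big(e^{itk}\Psi\Pi_-\big)R,
$$
where
$$
W_t=\Psi\big(e^{itk}(I-\widehat\Pi)+e^{-itk}\widehat\Pi\big)\in SU(2).
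$$
By \eqref{weak}, $\Phi_l=W^{(l)}(I+R)$ for $l=1,2$, where $W^{(l)}$ is a weak$^*$ limit of functions with values in $SU(2)$. Such a limit has the form
$$
\begin{pmatrix}a&b\\-\bar b&\bar a\end{pmatrix}.
$$
Moreover $\det W^{(l)}=\det\Phi_l=1$, so $W^{(l)}\in SU(2)$. The matrix $R$ does not depend on time and cancels in $G$. Hence $G=W^{(2)}(W^{(1)})^{-1}$ is unitary a.e. on $\R$.

Fact B gives $\|G\|\le1$ in $\C_+$. Together with $\det G=1$, this makes $G$ unitary throughout $\C_+$. Then $G^*=G^{-1}$ is holomorphic, so $G$ is constant. Thus $G=G(\infty)=I$ and $L_1=L_2$. $\blacksquare$

\medskip
{\it Proof of Theorem \ref{three}.} Let $K$ be the closure of the line $\R\omega$ in $(\R/2\pi\mathbb Z)^m$. Every $\theta\in K$ is the limit of a sequence $t_n\omega$ with $t_n\to+\infty$. By compactness and Lemma \ref{rigid}, $s(t_n)$ converges to a state $\mathbf s(\theta)$ which does not depend on the sequence. A diagonal argument shows that $\mathbf s$ is continuous on $K$. By Lemma \ref{flow}, $t\mapsto\mathbf s(t\omega)$ is a solution of \eqref{bcs}. It consists of limit states, so by the proof of Theorem \ref{two} its Weyl matrix is $fP(z,t)$, where $P$ solves \eqref{red}.

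Any sequence $t_n\to+\infty$ has a subsequence with $t_n\omega\to\theta$ for some $\theta\in K$. Along it both $s(t_n)$ and $\mathbf s(t_n\omega)$ tend to $\mathbf s(\theta)$. Therefore $s(t)-\mathbf s(t\omega)\to0$ weak$^*$, which gives both assertions. $\blacksquare$

\section{Examples. The three phases}

The formulas of this section are known from \cite{BLS,YKA,YTA,YDGF}. The theorems above show that they describe the actual behavior of the solutions. We write $z_j=x_j+iy_j$. If $\nu$ has a density $\nu'$ and \eqref{fin} holds, Stieltjes inversion recovers the limit states:
$$
\nu'(\e)S_\infty(\e)=\frac1{\pi g}\,\im f(\e+i0)\,P(\e).
$$

\begin{exa}{\bf No roots and one root.}\end{exa}
\noindent
If $Q$ is outer, then $\D(t)\to0$ and $L(z,t)\to\sqrt{Q(z)}\,\sigma_3$. This is Phase I.

If $m=1$, then $P=H(z)-x_1\sigma_3$, and \eqref{red} reads $i\dot\D=2x_1\D$. Here $k=w+x_1$ and $\omega_1=2x_1$. For a bounded band, Theorem \ref{three} provides a real constant $\gamma$ such that
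$$
\D(t)-y_1e^{-2ix_1t+i\gamma}\to0 .
$$
This is Phase II.

\begin{exa}{\bf Two roots.}\end{exa}
\noindent
A real shift of $z$ does not affect $|\D|$, so we may assume $x_1+x_2=0$. Then
$$
P_{11}=z^2+b,\qquad P_{12}=-\D_Pz-c,\qquad \dot\D_P=-2ic .
$$
We eliminate $b$ and $c$ by means of $P^2=p\bar p\,I$. For $r=|\D_P|^2$ this gives
$$
\dot r^{\,2}=4\big(r+(x_1-x_2)^2\big)\big(r-(y_1-y_2)^2\big)\big((y_1+y_2)^2-r\big).
$$
For $z_1\ne z_2$ the function $r$ is elliptic. If the band is bounded, then $|\D(t)|$ approaches a periodic function which oscillates between $|y_1-y_2|$ and $y_1+y_2$. This is Phase III.

\begin{exa}{\bf The interaction quench.}\end{exa}
\noindent
Let $\nu$ have constant density on $[-D,D]$. Start from the ground state with gap $\D_0>0$ for a coupling $g_0$:
$$
s(\e,0)=\frac{(\D_0,\,0,\,-\e)}{2\sqrt{\e^2+\D_0^2}},\qquad
g_0\int\frac{d\nu}{2\sqrt{\e^2+\D_0^2}}=1 .
$$
Let it evolve with the coupling $g$. Then
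$$
Q(z)=\Big(1-\frac g{g_0}-gzM(z)\Big)^2+g^2\D_0^2M(z)^2,
$$
where
$$
M(z)=\int\frac{d\nu(\e)}{2(\e-z)\sqrt{\e^2+\D_0^2}} .
$$
The data are analytic on the closed band, so Lemma \ref{crit} applies. Thus Theorem \ref{two} holds for all values of $g$, $\D_0$ and $D$, including those on the boundaries between the phases. Theorem \ref{three} holds whenever the roots are simple. The determination of the phase is reduced to counting the zeros of this explicit function, which is the calculation made in \cite{BL,YD}.

\begin{thebibliography}{YDGF}

\bibitem[BL]{BL} R. A. Barankov and L. S. Levitov, {\it Synchronization in the BCS pairing dynamics as a critical phenomenon}, Phys. Rev. Lett. 96 (2006), 230403.

\bibitem[BLS]{BLS} R. A. Barankov, L. S. Levitov and B. Z. Spivak, {\it Collective Rabi oscillations and solitons in a time-dependent BCS pairing problem}, Phys. Rev. Lett. 93 (2004), 160401.

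\bibitem[BP]{BP} S. V. Breimesser and D. B. Pearson, {\it Asymptotic value distribution for solutions of the Schr\"odinger equation}, Math. Phys. Anal. Geom. 3 (2000), 385--403.

\bibitem[D]{D} P. L. Duren, {\it Theory of $H^p$ spaces}, Academic Press, 1970.

\bibitem[FHSS]{FHSS} R. L. Frank, C. Hainzl, B. Schlein and R. Seiringer, {\it Incompatibility of time-dependent Bogoliubov--de-Gennes and Ginzburg--Landau equations}, Lett. Math. Phys. 106 (2016), 913--923.

\bibitem[PY]{PY} F. Peherstorfer and P. Yuditskii, {\it Asymptotic behavior of polynomials orthonormal on a homogeneous set}, J. Anal. Math. 89 (2003), 113--154.

\bibitem[R]{R} C. Remling, {\it The absolutely continuous spectrum of Jacobi matrices}, Ann. of Math. 174 (2011), 125--171.

\bibitem[Sk]{Sk} E. K. Sklyanin, {\it Separation of variables in the Gaudin model}, J. Soviet Math. 47 (1989), 2473--2488.

\bibitem[St]{St} E. M. Stein, {\it Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.

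\bibitem[V]{V} K. L. Vaninsky, {\it Equations of Camassa--Holm type and Jacobi ellipsoidal coordinates}, Comm. Pure Appl. Math. 58 (2005), 1149--1187.

\bibitem[VK]{VK} A. F. Volkov and Sh. M. Kogan, {\it Collisionless relaxation of the energy gap in superconductors}, Sov. Phys. JETP 38 (1974), 1018.

\bibitem[W]{W} H. Widom, {\it Extremal polynomials associated with a system of curves in the complex plane}, Adv. Math. 3 (1969), 127--232.

\bibitem[Y]{Y} D. J. Young et al., {\it Observing dynamical phases of BCS superconductors in a cavity QED simulator}, Nature 625 (2024), 679--684.

\bibitem[YAKE]{YAKE} E. A. Yuzbashyan, B. L. Altshuler, V. B. Kuznetsov and V. Z. Enolskii, {\it Solution for the dynamics of the BCS and central spin problems}, J. Phys. A 38 (2005), 7831.

\bibitem[YD]{YD} E. A. Yuzbashyan and M. Dzero, {\it Dynamical vanishing of the order parameter in a fermionic condensate}, Phys. Rev. Lett. 96 (2006), 230404.

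\bibitem[YDGF]{YDGF} E. A. Yuzbashyan, M. Dzero, V. Gurarie and M. S. Foster, {\it Quantum quench phase diagrams of an $s$-wave BCS--BEC condensate}, Phys. Rev. A 91 (2015), 033628.

\bibitem[YKA]{YKA} E. A. Yuzbashyan, V. B. Kuznetsov and B. L. Altshuler, {\it Integrable dynamics of coupled Fermi--Bose condensates}, Phys. Rev. B 72 (2005), 144524.

\bibitem[YTA]{YTA} E. A. Yuzbashyan, O. Tsyplyatyev and B. L. Altshuler, {\it Relaxation and persistent oscillations of the order parameter in fermionic condensates}, Phys. Rev. Lett. 96 (2006), 097005.

\end{thebibliography}

\end{document}
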